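# Ground fields of arithmetic hyperbolic reflection groups and the density of mirrors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground field of an arithmetic reflection group in $\mathbb H^n$, $n\ge4$, has degree at most $4$. The best previous bound was $25$. We also prove that compact arithmetic Coxeter polytopes exist only in dimensions $n\le10$. The best previous bound was $15$. The proof compares a lower bound for the density of mirrors, obtained from the spectrum of $\mathbb H^n$, with an upper bound obtained from Siegel's formula.

## 1. Introduction

An *arithmetic reflection group* is an arithmetic lattice in $\operatorname{Isom}(\mathbb H^n)$ generated by reflections. Its ground field $k$ is totally real. We write $d=[k:\mathbb Q]$, and $D$ for the discriminant of $k$. For $n\ge4$ the group is cocompact if and only if $k\ne\mathbb Q$.

Nikulin [N1] proved that $d$ is bounded for $4\le n\le9$. This completed the proof that there are finitely many maximal arithmetic reflection groups, a result obtained independently in [ABSW] and reproved in [FH]. The best known explicit bounds are the following.

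* **Degree.** One has $d\le7$ for $n=2$ (Linowitz [L]) and $d\le9$ for $n=3$ (Belolipetsky–Linowitz [BL]). For $n\ge4$ one has $d\le25$ (Nikulin [N2], combined with [BL]). Vinberg [V2] restricted $k$ to a short list when $n\ge14$.
* **Dimension.** In the cocompact case, Vinberg's bound $n\le29$ [V2] was recently lowered to $n\le15$; see Kolpakov [K] and the companion work cited there. Bugaenko [Bu] constructed examples over $\mathbb Q(\sqrt5)$ up to $n=8$.
* **Congruence groups.** Under the extra hypothesis that the reflection group is a congruence subgroup, Belolipetsky [Be] proved $d\le6$ for $n\ge4$, and $n\le12$ in the cocompact case.

Our result needs no extra hypothesis.

**Theorem 1.** *Let $k\neq\mathbb Q$ be the ground field of an arithmetic reflection group in $\mathbb H^n$, $n\ge4$. Then $n\le10$ and $d\le4$. More precisely, $k$ is restricted as follows.*

| $n$ | possible fields $k\ne\mathbb Q$ |
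|---|---|
| $4$ | $d=2,\ D\le60$; or $d=3,\ D\le529$; or $d=4,\ D\le6731$ |
| $5$ | $d=2,\ D\le33$; or $d=3,\ D\le273$; or $d=4,\ D=725$ |
| $6$ | $\mathbb Q(\sqrt2),\ \mathbb Q(\sqrt3),\ \mathbb Q(\sqrt5),\ \mathbb Q(\sqrt{13}),\ \mathbb Q(\cos\frac{2\pi}7)$ |
| $7$ | $\mathbb Q(\sqrt2),\ \mathbb Q(\sqrt3),\ \mathbb Q(\sqrt5)$ |
| $8$ | $\mathbb Q(\sqrt2),\ \mathbb Q(\sqrt5)$ |
| $9,\ 10$ | $\mathbb Q(\sqrt5)$ |

Together with [L] and [BL], this gives:

**Corollary 2.** *There are no compact arithmetic Coxeter polytopes in $\mathbb H^n$ for $n\ge11$. In every dimension $n\geq 2$, the ground field of an arithmetic reflection group has degree at most $9$.*

By Bugaenko's examples, the bound $d\le2$ is sharp for $n=7,8$. We do not claim that every listed field occurs, and we do not decide whether compact examples exist for $n=9,10$.

**Method.** In Section 2 we show that hyperplanes cutting $\mathbb H^n$ into bounded cells must have density at least of order $n^{3/2}$. The isoperimetric inequality gives only order $n$. In Sections 3 and 4 we bound the density of mirrors of an arithmetic group from above. Section 5 compares the two bounds.

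Several ingredients have precedents. Esselmann [E] applied mass formulas to reflective lattices over $\mathbb Z$. Ma [Ma] compared the volume of mirrors with the total volume for orthogonal modular varieties. Section 2 combines the familiar localization of the Laplacian by a quadratic partition of unity with the idea of mapping into a Hilbert space by means of walls, as in [BJS]. Class groups are controlled through class fields and the Armitage–Fröhlich theorem, as in [BL].

Throughout, $N=n+1$ and $g=\lfloor N/2\rfloor$. We write $\sigma_j$ for the volume of the unit sphere $S^j$, and put
$$t_n=\frac{4(n-1)}{\pi}.$$

## 2. A lower bound for the density of hyperplanes

Let $\mathcal H$ be a locally finite family of hyperplanes in $\mathbb H^n$, invariant under a cocompact lattice $\Lambda$. Passing to a subgroup of finite index, we may assume that $\Lambda$ is torsion free. The *density* $I$ of $\mathcal H$ is twice the $(n-1)$-volume of its image in $\Lambda\backslash\mathbb H^n$, divided by the volume of $\Lambda\backslash\mathbb H^n$.

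Unfolding and using normal coordinates around each hyperplane, we get
$$\operatorname*{mean}_{z\in\Lambda\backslash\mathbb H^n}\ \sum_{H\in\mathcal H}\phi(\operatorname{dist}(z,H))=I\int_0^\infty\phi(t)\cosh^{n-1}t\,dt \tag{2.1}$$
for every continuous compactly supported function $\phi$ on $[0,\infty)$. The *cells* of $\mathcal H$ are the components of the complement of its union.

**Theorem 3.** *If all cells of $\mathcal H$ are bounded, then $I\,\sigma_n/\sigma_{n-1}\ge t_n$.*

For the mirrors of any compact Coxeter polytope $P$, arithmetic or not, $I$ equals $\operatorname{vol}(\partial P)/\operatorname{vol}(P)$.

*Proof.* Choose a smooth nonincreasing function $\theta:\mathbb R\to[0,\pi/2]$ with $\theta(t)+\theta(-t)=\pi/2$, such that $\theta(t)=0$ for $t\ge T$, for some $T>0$. An *orientation* $\varepsilon$ is a choice of one side of each $H\in\mathcal H$. Let $\tau_{\varepsilon,H}$ be the signed distance to $H$, positive on the chosen side. Put
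$$u_\varepsilon(z)=\prod_{H\in\mathcal H}\cos\theta\big(\tau_{\varepsilon,H}(z)\big).$$
Reversing the choice at $H$ replaces the cosine by the sine. If $\operatorname{dist}(z,H)\ge T$, the factor at $H$ is $1$ when $z$ lies on the chosen side, and $0$ otherwise.

Fix a ball, and let $H_1,\dots,H_r$ be the hyperplanes within distance $T$ of it. Let $\tau_1,\dots,\tau_r$ be signed distances to them. On this ball all but $2^r$ of the functions $u_\varepsilon$ vanish. The remaining ones are the coordinates of the unit vector
$$\bigotimes_{i=1}^r\big(\cos\theta(\tau_i),\ \sin\theta(\tau_i)\big).$$
Each factor is orthogonal to its own derivative, so the terms given by the product rule are mutually orthogonal. Since $\theta'$ is even, we obtain
$$\sum_\varepsilon u_\varepsilon^2=1,\qquad \sum_\varepsilon|\nabla u_\varepsilon(z)|^2=\sum_{H}\theta'(\operatorname{dist}(z,H))^2. \tag{2.2}$$

Each $u_\varepsilon$ has compact support. Indeed, suppose that $u_\varepsilon(z_0)\ne0$ and $u_\varepsilon(z)\ne0$, where $z_0$ lies on no hyperplane. Every hyperplane meeting the segment $[z_0,z]$ is then within distance $T$ of one of its endpoints. By cocompactness, the number of such hyperplanes is uniformly bounded, and so are the diameters of the cells. Hence $\operatorname{dist}(z_0,z)$ is bounded.

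It follows that $\Lambda$ acts freely on $\{\varepsilon:u_\varepsilon\not\equiv0\}$. The bottom of the spectrum of $\mathbb H^n$ is $(n-1)^2/4$ [McK], so
$$\int_{\mathbb H^n}|\nabla u_\varepsilon|^2\ge\frac{(n-1)^2}4\int_{\mathbb H^n}u_\varepsilon^2 .$$
Sum this over representatives of the $\Lambda$-orbits and fold the integrals onto $\Lambda\backslash\mathbb H^n$. By (2.1) and (2.2),
$$\frac{(n-1)^2}4\le I\int_0^\infty\theta'(t)^2\cosh^{n-1}t\,dt .$$

Put $J=\int_0^\infty\cosh^{1-n}t\,dt=\sigma_{n-1}/(2\sigma_{n-2})$. The function $-\theta'$ can be any smooth, even, nonnegative, compactly supported function with integral $\pi/4$ over $[0,\infty)$. Taking normalized cutoffs of $\frac{\pi}{4J}\cosh^{1-n}t$, we make the last integral tend to $\pi^2/(16J)$. Thus $I\ge4(n-1)^2J/\pi^2$. The identity $\sigma_n=2\pi\sigma_{n-2}/(n-1)$ finishes the proof. ∎

## 3. Local densities

Let $F$ be a finite extension of $\mathbb Q_p$, with ring of integers $\mathfrak o$, uniformizer $\varpi$, and residue field of order $q$. Normalize $|\varpi|=q^{-1}$ and $\operatorname{vol}(\mathfrak o)=1$. Let $(V,Q)$ be a nondegenerate quadratic space over $F$ of dimension $N\ge5$, and put $B(x,y)=Q(x+y)-Q(x)-Q(y)$.

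Determinants are Gram determinants of $B$. We give $V$, and each nondegenerate subspace, the Haar measure $dx$ for which lattices have volume $\operatorname{vol}(L)=|\det L|^{1/2}$. Then $\operatorname{vol}(L)\operatorname{vol}(L^*)=1$, where $L^*$ is the dual lattice. On the quadric $X_m=\{Q=m\}$, $m\neq0$, we use the measure
$$\omega=|m|^{1-N/2}\,dx/dQ. \tag{3.1}$$
It is unchanged by the rescalings $(x,m)\mapsto(cx,c^2m)$ and $(Q,m)\mapsto(cQ,cm)$.

Call a pair of lattices $(L_0,L_1)$ in $V$ *admissible* if
$$\varpi L_0\subset L_1\subset L_0,\qquad Q(L_0)\subset\mathfrak o,\qquad Q(L_1)\subset\varpi\mathfrak o,\qquad B(L_0,L_1)\subset\varpi\mathfrak o .$$
Every admissible pair is contained in a maximal one, since an integral lattice containing $L_0$ lies in $L_0^*$. The map $(L_0,L_1)\mapsto(L_1,\varpi L_0)$ is an order-preserving bijection from the admissible pairs for $Q$ to those for $Q/\varpi$. We call it the *shift*.

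Fix a maximal pair. For $j=0,1$ put
$$\alpha_j=\sup_{|m|=q^{-j}}\omega(X_m\cap L_j),$$
and define
$$\lambda=\begin{cases}\alpha_0+\alpha_1&(N\text{ even}),\\ |2|^{-1/2}(\alpha_0+\alpha_1)&(N\text{ odd}).\end{cases}$$
For even $N$, put $\Delta=(-1)^{N/2}\det V$.

**Lemma 4.**

1. *We have $\lambda\le1+q^{-g}$, unless $(n,q)=(4,2)$, in which case $\lambda\le1.26$.*
2. *Suppose that $N$ is even and $F(\sqrt\Delta)/F$ is ramified. Then $\lambda<0.77$. Moreover, $\lambda\le q^{-1/2}+3q^{-n/2}$ if $q$ is odd, and $\lambda\le q^{-1}+3q^{-n/2}$ if $q$ is even.*

*Proof.* Let $a=\dim L_0/L_1$ and $b=\dim L_1/\varpi L_0$, so that $a+b=N$. The shift interchanges $a$ with $b$, and $\alpha_0$ with $\alpha_1$.

*Step 1: residue forms.* The form $Q$ induces a quadratic form $\bar Q$ on $L_0/L_1$. Suppose $x\in L_0$ satisfies $Q(x)\in\varpi\mathfrak o$ and $B(x,L_0)\subset\varpi\mathfrak o$. Then $(L_0,L_1+\mathfrak ox)$ is admissible, so $x\in L_1$. Thus $\bar Q$ has no nontrivial zero on the radical of its bilinear form.

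For odd $q$, this radical is therefore zero. For even $q$, the bilinear form is alternating, and $\bar Q$ restricted to the radical is the square of a linear form. So the radical is zero if $a$ is even, and is a line if $a$ is odd. The same statements hold for $Q/\varpi$ on $L_1/\varpi L_0$.

*Step 2: the volume of $L_0$.* Lift a nondegenerate subspace of $L_0/L_1$ of dimension $2\lfloor a/2\rfloor$ to a unimodular sublattice $U\subset L_0$. It splits off, and $L_1=\varpi U\perp(L_1\cap U^\perp)$. In the same way, choose $U'\subset L_1\cap U^\perp$ of rank $2\lfloor b/2\rfloor$ that is unimodular for $Q/\varpi$. It also splits off, because $B(L_0,U')\subset\varpi\mathfrak o$. Hence
$$L_0=U\perp U'\perp A,\qquad L_1=\varpi U\perp U'\perp(A\cap L_1),$$
and $\operatorname{vol}(L_0)=q^{-\lfloor b/2\rfloor}|\det A|^{1/2}$. There are three cases.

* If $a$ and $b$ are even, then $A=0$. Here $F(\sqrt\Delta)/F$ is unramified or trivial, because the signed determinant of a unimodular quadratic lattice of even rank is a unit congruent to a square modulo $4$.
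* If $a$ and $b$ are odd, then $A$ has a basis $z,z'$ with $z'\in L_1$. So $\det A=4Q(z)Q(z')-B(z,z')^2$ is divisible by $\varpi$, and by $\varpi^2$ if $q$ is even.
* If $N$ is odd, then $A=\mathfrak oz$ and $\det A=2Q(z)$, where $z\in L_1$ if $b$ is odd.

Therefore
$$\operatorname{vol}(L_0)\le\eta\,q^{-b/2},\qquad \eta=\begin{cases}|2|^{1/2}&N\text{ odd},\\ q^{-1/2}&q\text{ even and }a,b\text{ odd},\\ 1&\text{otherwise.}\end{cases}$$

*Step 3: bounds for $\alpha_0$.* Let $m$ be a unit. Then $\omega(X_m\cap L_0)=\lim_i\beta_i$, where
$$\beta_i=q^i\operatorname{vol}\{x\in L_0:Q(x)\equiv m \bmod\varpi^i\}.$$
We have $\beta_1=\operatorname{vol}(L_0)\,q^{1-a}\nu$, where $\nu$ is the number of solutions of $\bar Q=\bar m$. In particular, $\alpha_0=0$ if $a=0$.

Suppose first that $q$ is odd or $a$ is even. Hensel's lemma gives $\beta_i=\beta_1$ for all $i\geq1$. The standard count of points on a quadric gives $\nu\le q^{a-1}(1+q^{-\lfloor a/2\rfloor})$. Thus
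$$\alpha_0\le\eta\,q^{-b/2}\big(1+q^{-\lfloor a/2\rfloor}\big). \tag{3.2}$$

Now let $q$ be even and $a$ odd. Solving for the coordinate along the radical shows that $\nu=q^{a-1}$. Let $\psi$ be an additive character of $F$ with conductor $\mathfrak o$. For any nondegenerate lattice $L$ of rank $r$ and any $t\in F^\times$,
$$\Big|\int_L\psi(tQ(x))\,dx\Big|^2\le\int_L\Big|\int_L\psi(tB(x,y))\,dx\Big|\,dy\le\operatorname{vol}(L)\operatorname{vol}(t^{-1}L^*)=|t|^{-r}. \tag{3.3}$$
Also,
$$\beta_i-\beta_{i-1}=\int_{|t|=q^i}\int_{L_0}\psi\big(t(Q(x)-m)\big)\,dx\,dt .$$
The set $\{|t|=q^i\}$ has volume $(1-q^{-1})q^i$, and
$$\sum_{i\ge2}(1-q^{-1})q^{i(1-r/2)}\le q^{2-r}\qquad(r\ge4).$$
Taking $r=N$, we get
$$\alpha_0\le\eta\,q^{-b/2}+q^{1-n}. \tag{3.4}$$

If in addition $N$ is odd, we can do better. By Hensel's lemma, only one coset of $L_1$ can contribute to $\beta_i-\beta_{i-1}$ for $i\ge2$. It is the coset $x_0+L_1$, with $x_0\in A$, of the solution lying in the radical. The Gauss integral over this coset is the product of the integrals over $\varpi U\perp U'$ and over $x_0+\varpi A$. By (3.3), its absolute value is at most $|t|^{-n/2}\operatorname{vol}(\varpi A)\le|t|^{-n/2}\eta/q$. Taking $r=n$, we get
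$$\alpha_0\le\eta\big(q^{-b/2}+q^{1-n}\big). \tag{3.5}$$

*Step 4: conclusion.* By the shift, the same bounds hold for $\alpha_1$ with $a$ and $b$ interchanged. When $a,b\ge1$, convexity gives $q^{-a/2}+q^{-b/2}\le q^{-1/2}+q^{-n/2}$.

* *$q$ odd.* If $ab=0$, then (3.2) gives $\lambda\le1+q^{-g}$. Otherwise it gives $\lambda\le q^{-1/2}+3q^{-n/2}$. This is less than $1$, and less than $0.77$ when $n\ge5$.
* *$q$ even, $a$ and $b$ even.* If $ab=0$, then $\lambda\le1+q^{-g}$. Otherwise, since $N\ge6$, we get $\lambda\le q^{-1}+q^{-2}+2q^{-3}\le1$.
* *$q$ even, $a$ and $b$ odd.* By (3.4), $\lambda\le q^{-1}+q^{-N/2}+2q^{1-n}$. This is at most $3/4$, and at most $q^{-1}+3q^{-n/2}$.
* *$q$ even, $N$ odd.* By (3.2) and (3.5),
$$\lambda\le\max\{1,\ q^{-1/2}+q^{-n/2}+q^{-N/2}\}+q^{1-n}.$$
The maximum equals $1$ unless $(n,q)=(4,2)$, and $q^{1-n}\le q^{-g}$. For $(n,q)=(4,2)$ the right side is less than $1.26$.

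This proves (1). In (2), both $a$ and $b$ are odd by Step 2, so the first and third cases apply. ∎

## 4. The main inequality

From now on, $\Gamma$ is an arithmetic reflection group in $\mathbb H^n$, $n\ge4$, with ground field $k\ne\mathbb Q$. By Vinberg [V1], $\Gamma$ acts by isometries on an $\mathcal O_k$-lattice $M$ in an $N$-dimensional quadratic space $(V,Q)$ over $k$. The form $Q$ has signature $(n,1)$ at one real place $v_0$ and is positive definite at the others. In particular, $Q$ is anisotropic and $\Gamma$ is cocompact.

Call $x\in V$ a *root* if the reflection $r_x(y)=y-B(x,y)x/Q(x)$ belongs to $\Gamma$. We do not normalize roots. They span $V$, and $Q(x)$ is totally positive for each root $x$. For any roots $x,y$,
$$\frac{B(x,y)^2}{Q(x)Q(y)}=\operatorname{tr}(r_xr_y)-N+4\in\mathcal O_k. \tag{4.1}$$

Let $\mathfrak p$ be a prime of $k$, of norm $q$. For $j=0,1$, consider the $\mathfrak o_{\mathfrak p}$-span of the roots with $\operatorname{ord}_{\mathfrak p}Q(x)\ge j$. By (4.1), these two modules are integral, hence are lattices, and they form an admissible pair. Enlarge it to a maximal pair $(L_{\mathfrak p,0},L_{\mathfrak p,1})$.

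For almost all $\mathfrak p$, the lattice $M_{\mathfrak p}$ is unimodular and $\mathfrak p\nmid2$. A root that is primitive in $M_{\mathfrak p}$ then has unit norm, because its reflection preserves $M_{\mathfrak p}$. At these primes we may therefore take the maximal pair to be $(M_{\mathfrak p},\varpi M_{\mathfrak p})$, and we do so.

Let $\alpha_{\mathfrak p,j}$ and $\lambda_{\mathfrak p}$ be the numbers defined in Section 3. Let $s$ be the number of square classes of totally positive elements of $k$ having even valuation at every prime. Then
$$s=|\mathrm{Cl}^+[2]|,$$
where $\mathrm{Cl}^+$ is the narrow class group. Indeed, sending $m$ with $(m)=\mathfrak a^2$ to $[\mathfrak a]$ maps this group of square classes onto the image of $\mathrm{Cl}^+[2]$ in the class group $\mathrm{Cl}$. The kernel is the group of totally positive units modulo squares. It has the same order as $\ker(\mathrm{Cl}^+\to\mathrm{Cl})$, which is contained in $\mathrm{Cl}^+[2]$.

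**Proposition 5.** *With $c_n=2^{g-1}\sigma_n$, we have*
$$t_n\le s\,c_n^{\,d}\,D^{-n/2}\prod_{\mathfrak p}\lambda_{\mathfrak p}. \tag{4.2}$$

*Proof.* Choose a representative $m$ for each square class of norms of roots. Write $\operatorname{ord}_{\mathfrak p}m=2i+j$ with $j\in\{0,1\}$, and put
$$\Omega_{\mathfrak p}(m)=X_m(k_{\mathfrak p})\cap\varpi^iL_{\mathfrak p,j},\qquad Y_m=X_m(k)\cap\prod_{\mathfrak p}\Omega_{\mathfrak p}(m).$$
Every root of norm $m$ lies in $Y_m$, and $\omega_{\mathfrak p}(\Omega_{\mathfrak p}(m))\le\alpha_{\mathfrak p,j}$. Outside a fixed finite set of primes we have $j=0$ and $\alpha_{\mathfrak p,1}=0$. Each vector of parities $(j_{\mathfrak p})$ arises from at most $s$ square classes. So there are finitely many $m$, and
$$\sum_m\prod_{\mathfrak p}\omega_{\mathfrak p}(\Omega_{\mathfrak p}(m))\le s\prod_{\mathfrak p}(\alpha_{\mathfrak p,0}+\alpha_{\mathfrak p,1}). \tag{4.3}$$

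Let $G=\operatorname{Spin}(V)$. Let $K\subset G(\mathbb A_f)$ be the compact open stabilizer of all the local pairs, and put $\Lambda=G(k)\cap K$. This group acts on $\mathbb H^n$ as a cocompact lattice. The family
$$\mathcal H=\{x^\perp:x\in\textstyle\bigcup_mY_m\}$$
is $\Lambda$-invariant. It is locally finite, because each $Y_m$ lies in an $\mathcal O_k$-lattice and $Q$ is definite away from $v_0$. It contains all mirrors of $\Gamma$, so its cells are bounded.

We compute its density by Siegel's mean value formula (see [W] and [BR]). For a continuous compactly supported function $f$ on $X_m(k_\infty)$, it reads
$$\operatorname*{mean}_{\gamma\in\Lambda\backslash G(k_\infty)}\ \sum_{x\in Y_m}f(\gamma^{-1}x)=D^{-n/2}\int f\,d\omega_\infty\ \prod_{\mathfrak p}\omega_{\mathfrak p}(\Omega_{\mathfrak p}(m)). \tag{4.4}$$
At real places, $\omega$ is defined by (3.1), with $dx$ the Lebesgue measure in coordinates where $B$ is diagonal with entries $\pm1$.

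We recall why (4.4) holds with this normalization. The stabilizer of $x\in X_m(k)$ is $\operatorname{Spin}(x^\perp)$. Both it and $G$ are semisimple and simply connected, so both have Tamagawa number $1$. The group $G$ is transitive on the points of $X_m$ over each $k_{\mathfrak p}$ by Kneser's vanishing theorem, over $\mathbb R$ by connectedness, and hence over $k$ by the Hasse principle [PR, Ch. 6]. By unfolding, the mean of $\sum_{x\in X_m(k)}\Phi(\gamma^{-1}x)$ over $G(k)\backslash G(\mathbb A)$ equals the integral of $\Phi$ for the Tamagawa measure on $X_m(\mathbb A)$. That measure is $D^{-n/2}\prod_v\omega_v$, since the factors $|\det V|_v^{1/2}|m|_v^{1-N/2}$ have product $1$. Finally, strong approximation [PR, Ch. 7] gives $G(k)\backslash G(\mathbb A)/K=\Lambda\backslash G(k_\infty)$.

At a real place, division by $\sqrt{2m}$ identifies $X_m$ with the quadric $B(x,x)=1$, and $\omega$ with $2^{N/2-1}$ times its standard measure. Each definite place therefore has total mass $2^{N/2-1}\sigma_n$. At $v_0$, write the points of the quadric as $(\sinh t,\ y\cosh t)$, with $t\in\mathbb R$ and $y\in S^{n-1}$. The standard measure is $\cosh^{n-1}t\,dt\,dy$, and $|t|$ is the distance from the base point of $\mathbb H^n$ to the corresponding hyperplane.

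Apply (4.4) to $f=\phi(|t|)$ and sum over $m$. Each hyperplane of $\mathcal H$ comes from exactly two vectors $\pm x$. Comparison with (2.1) gives
$$I\,\frac{\sigma_n}{\sigma_{n-1}}=D^{-n/2}\big(2^{N/2-1}\sigma_n\big)^d\sum_m\prod_{\mathfrak p}\omega_{\mathfrak p}(\Omega_{\mathfrak p}(m)).$$
Now use Theorem 3, inequality (4.3), and, for odd $N$, the identity $\prod_{\mathfrak p}|2|_{\mathfrak p}^{1/2}=2^{-d/2}$. ∎

Put $C_n=c_n\zeta(g)/\zeta(2g)$ for $n\ge5$, and $C_4=1.008\,c_4\zeta(2)/\zeta(4)$. At most $d$ primes of $k$ lie over each rational prime, so Lemma 4(1) gives
$$t_n\le s\,C_n^{\,d}\,D^{-n/2}. \tag{4.5}$$
All the local bounds used here are at least $1$. Hence for any single prime $\mathfrak p$ we also have
$$t_n\le\lambda_{\mathfrak p}\,s\,C_n^{\,d}\,D^{-n/2}. \tag{4.6}$$
From $c_4=16\pi^2/3$, $c_5=4\pi^3$ and $c_{n+2}=\frac{4\pi}{n+1}c_n$, we obtain the following values.

| $n$ | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 | 12 | $\ge13$ |
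|---|---|---|---|---|---|---|---|---|---|---|
| $C_n\le$ | 81 | 146.6 | 156.4 | 280 | 256 | 422.7 | 343.6 | 521.6 | 385.4 | 542 |
| $t_n>$ | 3.8 | 5.09 | 6.36 | 7.63 | 8.91 | 10.18 | 11.45 | 12.73 | 14 | 15 |

**Lemma 6.** *Suppose that $n\equiv3\pmod4$, or that $n$ is odd and $d$ is even. Then some prime of $k$, whose norm $q$ is even or satisfies $q\equiv3\pmod 4$, ramifies in $k(\sqrt\Delta)$.*

*Proof.* The element $\Delta$ is negative at exactly one real place if $n\equiv3\pmod4$, and at exactly $d-1$ real places if $n\equiv1\pmod4$. Under our hypotheses this number is odd. By Hilbert reciprocity, $(-1,\Delta)_{\mathfrak p}=-1$ for some prime $\mathfrak p$. Units are norms from unramified extensions, so $\mathfrak p$ ramifies. Also $-1$ is not a square in $k_{\mathfrak p}$, so $q\not\equiv1\pmod4$. ∎

## 5. Proof of Theorem 1

### 5.1. Facts about number fields

The *root discriminant* of a field of degree $r$ is the $r$-th root of the absolute value of its discriminant. We use the following known results, all of them unconditional.

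**(F1)** (Odlyzko, Serre, Poitou; see [P], [O].) A number field of degree $r$ has root discriminant greater than $22.38\exp(-7.1\,r^{-2/3})$. If it is totally real, its root discriminant is greater than $60.8\exp(-8.6\,r^{-2/3})$.

The first bound exceeds $7.3,\ 8.5,\ 9.5,\ 13$ for $r\ge16,\ 20,\ 24,\ 48$ respectively. The second exceeds $22$ for $r\ge32$, and $49$ for $r\ge256$.

**(F2)** (See Voight [Vo].) A totally real field of root discriminant at most $14$ has degree at most $9$. If its root discriminant is at most $11$, its degree is at most $6$. The smallest discriminants of totally real fields are listed below. Each belongs to exactly one field.

| degree | smallest discriminants |
|---|---|
| 3 | 49, 81, 148 |
| 4 | 725, 1125, 1600, 1957 |
| 5 | 14641, 24217, 36497, 38569, 65657 |
| 6 | 300125, 371293, 434581 |

Totally real cubic fields of discriminant less than $1957$ have class number one [C, Appendix B].

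**(F3)** (Armitage–Fröhlich [AF].) We have $s\le2^{\lfloor d/2\rfloor}h_2$, where $h_2=|\mathrm{Cl}[2]|$.

**(F4)** For $d=2$, genus theory gives $s=2^{e-1}$, where $e$ is the number of primes dividing $D$. Also $s=1$ for the fields of discriminant $49$, $81$ and $14641$. These are the maximal real subfields of $\mathbb Q(\zeta_7)$, $\mathbb Q(\zeta_9)$ and $\mathbb Q(\zeta_{11})$. Each of these cyclotomic fields has class number one and is ramified over its real subfield at a finite prime, so the real subfield has narrow class number one.

### 5.2. Bounding $s$

Put $\rho=D^{1/d}$, and let $h$ be the class number of $k$. By class field theory, $\rho$ is also the root discriminant of a totally real field of degree $dh$, and of a field of degree $ds$. Both $s$ and $h_2$ are powers of $2$.

**Lemma 7.** *We have $d\le6$. Moreover $s\le2$, unless $n=4$, $s=4$, and either $(d,D)=(2,60)$ or $d=4$ and $D\le6731$.*

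*Proof.* Since $C_n\le3^n$, inequality (4.5) gives $3.8\,(D/9^d)^{n/2}\le s$. If $s\le2$, then $\rho<9$, and $d\le6$ by (F2).

Suppose that $s\ge4$. Whether or not $D\le9^d$, we then have
$$(\rho/9)^{2d}\le s/3.8. \tag{5.1}$$
Every ideal class contains an integral ideal of norm at most $d!\,d^{-d}\sqrt D\le2^{1-d}\sqrt D$. The number of integral ideals of norm at most $X$ is at most $X^2\zeta_k(2)$. Hence $h\le4^{1-d}\zeta(2)^dD$. With (F3) and (5.1), this gives
$$\rho\le\tfrac{81}{4}\sqrt2\,\zeta(2)\,(4/3.8)^{1/d}<49 .$$
From (F3) and (5.1) we also have $\rho\le10.71\max\{1,h_2/3.8\}^{1/4}$. We alternate this inequality with (F1) and (F2), applied to the Hilbert class field:
$$\begin{aligned}
\rho<49&\ \Rightarrow\ dh<256\ \Rightarrow\ h_2\le64\ \Rightarrow\ \rho<22,\\
\rho<22&\ \Rightarrow\ dh<32\ \Rightarrow\ h_2\le8\ \Rightarrow\ \rho<13,\\
\rho<13&\ \Rightarrow\ dh\le9\ \Rightarrow\ h_2\le4\ \Rightarrow\ \rho<11\ \Rightarrow\ dh\le6 .
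\end{aligned}$$
So $d\le6$. By (F3), either $s=4$ or $(d,s)=(6,8)$. We go through the degrees, applying (F1) to the field of degree $ds$.

* If $d=6$, then (5.1) gives $\rho<9.1$ for $s=4$, and $\rho<9.6$ for $s=8$. Both contradict (F1).
* If $d=5$, then $44000<8.5^5<D<61000$. This contradicts (F2).
* If $d=4$, then $2800<7.3^4<D\le6731$.
* If $d=3$, then $D<11^3$, so $h=1$. Then $s\le2$ by (F3), a contradiction.
* If $d=2$, then $D\le83$ and $D$ has three prime factors. So $D=60$.

Finally, for $n\ge5$ and $s=4$, inequality (4.5) gives $D<50$ if $d=2$, and $D<2700$ if $d=4$. So the two surviving cases require $n=4$. ∎

The exceptional cases of Lemma 7 are allowed by Theorem 1. We may therefore assume from now on that $s\le2$ and $d\le6$.

### 5.3. Dimension four

By (4.5), $D<0.726\cdot9^d$. For $d\le4$ this implies the bounds in Theorem 1. For $d=5,6$, (F2) leaves six fields:

| $D$ | field or defining polynomial |
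|---|---|
| 14641 | $\mathbb Q(\cos\frac{2\pi}{11})$ |
| 24217 | $x^5-5x^3-x^2+3x+1$ |
| 36497 | $x^5-2x^4-3x^3+5x^2+x-1$ |
| 38569 | $x^5-5x^3+4x-1$ |
| 300125 | $\mathbb Q(\sqrt5,\cos\frac{2\pi}7)$ |
| 371293 | $\mathbb Q(\cos\frac{2\pi}{13})$ |

None of these has a prime of norm $2$. Indeed, the three polynomials have no root modulo $2$, and $2$ is inert in $\mathbb Q(\cos\frac{2\pi}{11})$, $\mathbb Q(\sqrt5)$ and $\mathbb Q(\sqrt{13})$. By Lemma 4(1),
$$\prod\lambda_{\mathfrak p}\le(17/16)^{3}\prod_{p\ge3}(1+p^{-2})^6=(17/16)^3(12/\pi^2)^6<4 .$$
The first two fields also have no prime of norm $3$: the prime $3$ is inert in the first, and the polynomial of the second has no root modulo $3$. For these two fields,
$$\prod\lambda_{\mathfrak p}\le(17/16)^2(82/81)^2(10.8/\pi^2)^5<1.82 .$$

The number $c_4^d/D^2$ is less than $1.89$ for the first field, less than $0.69$ for the second, and less than $0.31$ for the others. For the first field $s=1$. So the right side of (4.2) is less than
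$$1.89\cdot1.82,\qquad 2\cdot0.69\cdot1.82,\qquad 2\cdot0.31\cdot4,$$
respectively. All three are less than $3.5<t_4$. Hence $d\le4$.

### 5.4. Dimensions at least five

With $s\le2$, inequality (4.5) gives $D\le(2C_n^d/t_n)^{2/n}$. This yields the strict upper bounds for $D$ in the next table. A dash means that the bound is below the smallest discriminant in (F2).

| | $d=2$ | $d=3$ | $d=4$ | $d=5$ | $d=6$ |
|---|---|---|---|---|---|
| $n=5$ | 38 | 274 | 2012 | 14800 | – |
| $n=6$ | 20 | 107 | – | – | – |
| $n=7$ | 18 | 86 | – | – | – |
| $n=8,9$ | 12 | – | – | – | – |
| $n\ge10$ | 8 | – | – | – | – |

The real quadratic discriminants below $20$ are $5,8,12,13,17$. We now exclude the remaining cases not listed in Theorem 1, using (F4) for the value of $s$. In odd dimensions, $\mathfrak p$ denotes the ramified prime given by Lemma 6 unless stated otherwise, and $\lambda_{\mathfrak p}$ is bounded by Lemma 4(2).

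**The case $n=5$.** If $d=5$, then $D=14641$ and $s=1$. But then (4.5) gives $D<11300$, a contradiction.

If $d$ is even, we use (4.6) with $\lambda_{\mathfrak p}<0.77$. It gives $D\le33$ for $d=2$, and $D<1820$ for $d=4$.

It remains to exclude the quartic fields $\mathbb Q(\cos\frac{2\pi}{15})$ and $\mathbb Q(\sqrt2,\sqrt5)$, of discriminants $1125$ and $1600$. Both contain $\mathbb Q(\sqrt5)$, in which $2$, $3$ and $7$ are inert. So the norm of $\mathfrak p$ is either even and at least $4$, or odd and at least $11$. Hence $\lambda_{\mathfrak p}<0.344$. The product of the other local factors is at most
$$(1+4^{-3})^2\prod_{p\ge3}(1+p^{-3})^4<1.26 .$$
Since $c_5^4/1125^{5/2}<5.58$, the right side of (4.2) is less than $2\cdot5.58\cdot0.344\cdot1.26<4.9<t_5$.

**The case $n=6$.** For $D=17$ we have $s=1$ and $156.4^2/17^3<5<t_6$.

For $D=81$ we have $s=1$, and $2$ is inert. So the right side of (4.2) is at most
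$$(156.4/81)^3\,(8/9)^3\,(1+8^{-3})<5.1<t_6 .$$

**The case $n=7$.** For $D=13$ and $D=17$ we have $s=1$. The right side of (4.6) is at most $0.77\cdot280^2/13^{7/2}<7.63<t_7$.

For $D=81$ we have $s=1$ and $280^3/81^{7/2}<5<t_7$.

For $D=49$ we choose the ramified prime differently. One of the units $u=2\cos(2\pi j/7)$, $j=1,2,3$, is negative at $v_0$. It is congruent to $2\equiv3^2$ modulo the prime over $7$, so it is a square in the completion at that prime. The element $\Delta$ is negative only at $v_0$. By Hilbert reciprocity, $(u,\Delta)_{\mathfrak p}=-1$ for some prime $\mathfrak p\nmid7$. This prime ramifies in $k(\sqrt\Delta)$, and its norm is $8$ or at least $13$. Hence $\lambda_{\mathfrak p}<0.28$. Since $s=1$, the right side of (4.6) is less than $0.28\cdot280^3/7^7<7.5<t_7$.

**The case $n=9$.** For $D=8$ we have $s=1$ and $\lambda_{\mathfrak p}<0.64$. The right side of (4.6) is less than $0.64\cdot422.7^2/8^{9/2}<9.9<t_9$.

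**The case $n\ge11$.** Here $k=\mathbb Q(\sqrt5)$ and $s=1$.

For $n=11$, the norm of $\mathfrak p$ is $4$ or at least $11$, so $\lambda_{\mathfrak p}<0.302$. The right side of (4.6) is less than
$$0.302\cdot521.6^2/5^{11/2}<11.8<t_{11}.$$
For $n=12$, the right side of (4.5) is at most $385.4^2/5^6<9.6<t_{12}$. For $n\ge13$, it is at most $542^2/5^{13/2}<8.5<t_n$.

This completes the proof of Theorem 1. ∎
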